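# The lifespan of viscous Gröbli triangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar Navier–Stokes flow issued from three point vortices in a self-similar (Gröbli) configuration, at small inverse Reynolds number $\delta$. In the expanding case we determine how and when the expansion ends. The solution stays close to three Lamb–Oseen vortices while the triangle drifts to the equilateral shape. It stops growing at a time $\exp((\Theta+o(1))\delta^{-2})$, with $\Theta$ explicit, and then contracts. In the collapsing case the Lamb–Oseen description holds until the cores are a fixed fraction of the size of the triangle. Finally, a change of order $\delta^2$ in one circulation can cancel the drift. This gives solutions whose relaxation time is doubly exponential in the Reynolds number.

## 1. Introduction

The Helmholtz–Kirchhoff system is the basic model for concentrated planar vortices. Gallay [7] proved that a weakly viscous flow starting from Dirac masses is close to a sum of Lamb–Oseen vortices following this system, on every fixed collision-free time interval. Much longer times were later reached for rigid configurations: dipoles [3], pairs [16] and crystals [2].

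The simplest non-rigid motions are Gröbli's triangles, which expand or collapse self-similarly [1]. For the Euler equations, expanding ones were desingularized in [15]. The viscous problem was treated by Dolce and Tirotta [4, Theorem 1.2]. In units of the advection time, they justify the expansion up to $\exp(\delta^{-p})$ and the collapse up to $1-\delta^{p'}$, for small $p,p'>0$. Nguyen [14] independently obtained every $p'<1$.

Two questions are raised in [4, Remarks 1.4 and 1.5]. The first is how and when the expansion stops; a drift towards a relative equilibrium on the time scale $\exp(c\delta^{-2})$ is suggested there. The second is whether the doubly exponential upper bound of Gallay and Rodrigues [8] on the relaxation time to a single vortex can be improved. We answer the first question, show that two exponentials are necessary in the second, and reach the endpoint $p'=1$.

### 1.1. Mathematical setting

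We identify $\mathbb R^2$ with $\mathbb C$ and consider the unique solution [5] of
$$\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},\qquad \omega(0)=\sum_{i=1}^3\gamma_i\delta_{z_i^{\rm in}}.$$
Two circulations of a Gröbli triangle have the same sign. By the symmetries and scalings of the equation we may assume
$$\gamma_1,\gamma_2>0,\qquad \gamma_1+\gamma_2=1,\qquad z_1^{\rm in}-z_2^{\rm in}=1,\qquad \sum_i\gamma_iz_i^{\rm in}=0 .$$
Then $\delta:=\nu$ is the inverse Reynolds number. In particular, all our results are uniform in the initial size of the triangle.

We describe a triangle $Z=(Z_1,Z_2,Z_3)$ by
$$p=Z_1-Z_2,\qquad q=Z_3-\gamma_1Z_1-\gamma_2Z_2,\qquad \mathsf z=q/p=|\mathsf z|e^{\mathrm i\vartheta},$$
and we set
$$\sigma=\sum_{i<j}\gamma_i\gamma_j,\qquad m_1=\gamma_1\gamma_2,\qquad m_2=\frac{\gamma_3}{1+\gamma_3},\qquad R^2=-\frac{m_1}{m_2}.$$
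Gröbli's conditions are $\sigma=0$ and $|\mathsf z|=R$ (Aref's circle). We always start from $\mathsf z=Re^{\mathrm i\vartheta_0}$. With $(\mathsf n_1,\mathsf n_2,\mathsf n_3)=(\gamma_2,-\gamma_1,Re^{\mathrm i\vartheta})$, define
$$\alpha(\vartheta)=\frac{\gamma_3R\sin\vartheta}{\pi}\Big(\frac1{|\mathsf n_3-\mathsf n_1|^2}-\frac1{|\mathsf n_3-\mathsf n_2|^2}\Big),\qquad \Sigma(\vartheta)=\frac1{16\pi^2}\sum_i\Big|\sum_{j\ne i}\frac{\gamma_j}{(\mathsf n_i-\mathsf n_j)^2}\Big|^2 .$$
For $\sigma=0$, the point vortex solution $z_i(t)$ is self-similar, and
$$d(t):=|z_1(t)-z_2(t)|=\sqrt{1+\alpha_0t},\qquad \alpha_0=\alpha(\vartheta_0).$$
Let $\vartheta_e\in(0,\pi)$ be the angle of the equilateral triangle. Up to exchanging the labels 1 and 2, the expanding triangles are those with $\vartheta_0\in(\vartheta_e,\pi)$.

Write $\omega=\sum_i\gamma_i\rho_i$, where the probability density $\rho_i$ solves $\partial_t\rho_i+u\cdot\nabla\rho_i=\delta\Delta\rho_i$ with datum $\delta_{z_i^{\rm in}}$. From now on $Z_i(t)=\int x\rho_i\,dx$, and $p,q,\mathsf z,\vartheta$ refer to this triangle. With $G(\xi)=\frac1{4\pi}e^{-|\xi|^2/4}$, the aspect ratio and the error are
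$$\epsilon(t)=\frac{\sqrt{\delta t}}{|p(t)|},\qquad \mathcal E(t)=\sum_i\Big\|\rho_i(t)-\frac1{\delta t}G\Big(\frac{\cdot-Z_i(t)}{\sqrt{\delta t}}\Big)\Big\|_{L^1}.$$

One universal constant enters the results. Let $A(r)=4(e^{r^2/4}-1)/r^2$, and let $\mathsf f$ be the solution of
$$\mathsf f''+\frac{\mathsf f'}r-\frac{4\mathsf f}{r^2}+\frac{\mathsf f}{A}=0\tag{1.1}$$
that is regular at $0$ and satisfies $\mathsf f\sim r^2$ at infinity. It is positive by Lemma 3.3. We put
$$c_*=2\pi\int_0^\infty\frac{r^3\mathsf f}{A}\,dr,\qquad \tau(\vartheta)=\frac{\gamma_1\gamma_2}{c_*}\int_\vartheta^{\vartheta_0}\frac{\alpha^3}{\Sigma},\qquad \Theta=\tau(\vartheta_e).$$

### 1.2. Main results

**Theorem 1.1 (expanding case).** *Let $\sigma=0$ and $\vartheta_0\in(\vartheta_e,\pi)$. There is $C_0>1$ such that, for every $\mu\in(0,1)$, there are $C,\delta_0>0$ for which the following holds when $\delta\le\delta_0$.*

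(i) *The first time $T_*\ge1$ at which $|Z_1-Z_2|$ has zero derivative is finite, and*
$$|\delta^2\log T_*-\Theta|\le C\delta^{1/10},\qquad C_0^{-1}\delta^{1/4}\le\epsilon(T_*)\le C_0\delta^{1/4}.$$
*There is $T_\mu\in(T_*,C_0T_*)$ with $|p(T_\mu)|\le\mu|p(T_*)|$.*

(ii) *For $0<t\le T_\mu$ one has $\epsilon\le C\delta^{1/4}$ and*
$$\mathcal E\le C(\epsilon^2+\delta)\sqrt{\log(e+\epsilon^2/\delta)},\qquad \big||\mathsf z|-R\big|\le C\delta^{1/2},\qquad |\tau(\vartheta)-\delta^2\log(1+t)|\le C\delta^{1/10}.$$
*For each fixed $\theta<1$ and small $\delta$, one has $\epsilon^2+\mathcal E\le C_\theta\delta$ as long as $\log t\le\theta\,\Theta\,\delta^{-2}$.*

(iii) *If $\log(e+t)\le1/\delta$, then $|Z_i(t)-z_i(t)|\le C\delta^2\log^2(e+t)\,d(t)$.*

**Theorem 1.2 (collapsing case).** *Let $\sigma=0$ and $\alpha_0<0$, and let $T_c=1/|\alpha_0|$ be the collapse time. There are $C,\delta_0>0$ such that, for $\delta\le\delta_0$ and $0<t\le(1-C\delta)T_c$,*
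$$\mathcal E(t)\le\frac{C\delta}{1-t/T_c},\qquad |Z_i(t)-z_i(t)|\le\frac{C\delta^2}{(1-t/T_c)^{3/2}}.$$

**Remark 1.3.** Part (iii) gives closeness to the inviscid trajectory up to $\exp(\delta^{-p})$ for every $p<1$. Part (i) shows that the expansion does end at the time scale reached in (ii). Theorem 1.2 extends the rates of [14] to the scale $1-t/T_c\simeq\delta$, at which the core size is comparable to the sides of the triangle.

**Remark 1.4.** After $T_*$ we follow the contraction by any fixed factor. We do not follow it until the cores touch, and we prove nothing about merging.

### 1.3. Doubly exponential metastability

Every solution converges to a single Lamb–Oseen vortex [10], within a time of order at most $\exp(\exp(C\delta^{-2}))$ [8]. In the next statement, $\alpha$ and $\Sigma$ are computed with $\sigma=0$. Since $\Sigma/\alpha^2\to\infty$ as $\vartheta\to\pi$, there are angles that satisfy its hypothesis.

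**Theorem 1.5.** *Let $\vartheta_0\in(\vartheta_e,\pi)$ satisfy $(\Sigma/\alpha^2)'(\vartheta_0)>0$, and take*
$$\gamma_3=-\gamma_1\gamma_2+\sigma,\qquad \sigma=-2\pi c_*\delta^2\,\Sigma(\vartheta_0)/\alpha(\vartheta_0)^2 .$$
*There are $c,C,\delta_0>0$ such that, for $\delta\le\delta_0$ and $0<t\le\exp(\exp(c/\delta))$,*
$$\epsilon^2+\mathcal E\le C\delta,\qquad |\mathsf z-Re^{\mathrm i\vartheta_0}|\le C\delta^{1/11}.$$
*On this interval, $\omega(t)$ is at $L^1$ distance at least $|\gamma_3|/2$ from every Lamb–Oseen vortex with the same total circulation.*

So the general bound on the relaxation time cannot be reduced to a single exponential. The gap between $\delta^{-1}$ and $\delta^{-2}$ in the inner exponential remains open.

### 1.4. Main ideas

We construct no approximate solution. The proof has three ingredients.

◆ *A nonlinear functional.* The works [2, 3, 4, 14] use Arnold's quadratic form around an approximate solution. We use the full energy–Casimir functional, and derive its coercivity from the linear results of Gallay and Šverák [9]. Meyer [12] used energy and rearrangement inequalities in a related inviscid problem.

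◆ *Absorption of the tails.* Vorticity that leaves a core is removed by an absorbing potential and counted in $L^1$. The loss rate is bounded through high moments adapted to the streamlines, with a symmetrization that goes back to [11]. In the expanding regime this rate is $e^{-c/\delta}$.

◆ *The drift by duality.* A strained core acquires a quadrupole moment [13, 7], which modifies the speed of the vortices [3]. We compute this moment up to a time derivative by testing the equation against one function, in the spirit of the pseudo-momenta of [16]. The result is the system
$$\vartheta'\approx-\frac1{m_1a}\Big(\frac\sigma{2\pi}+\frac{c_*\delta^2\Sigma(\vartheta)}{a^2}\Big),\qquad a'\approx\alpha(\vartheta)-a,$$
for $a=|p|^2/t$, in the time variable $\log t$.

### 1.5. Notations and conventions

We set $s=\log t$, $a=|p|^2/t=\delta/\epsilon^2$ and $L=\log(1/\delta)$. On functions of time, a prime is $d/ds$ and a dot is $d/dt$. We write $r=|\xi|$ and $[w]_k=\int(1+r)^k|w|\,d\xi$. Without an index, $[w]_k$ means $\max_i[w_i]_k$.

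Throughout, $\delta$ is small and $|\sigma|\lesssim\delta^2$. Constants may depend on $\gamma_1$ and $\vartheta_0$, but never on $\delta$, on time, or on the exponent $n$ of Section 5.1.

## 2. Helmholtz–Kirchhoff dynamics near Aref's circle

Let $\sigma=0$ for the moment. Then $R^2=1-\gamma_1\gamma_2>\max(\gamma_1,\gamma_2)^2$, so the circle contains no collision. Moreover,
$$\alpha=\frac{|\gamma_3|R\sin\vartheta\,(\gamma_2-\gamma_1-2R\cos\vartheta)}{\pi|\mathsf n_3-\mathsf n_1|^2|\mathsf n_3-\mathsf n_2|^2}.$$
Thus $\alpha>0$ on $(\vartheta_e,\pi)$, with a simple zero at $\vartheta_e$. Also $\Sigma>0$ on the whole circle: its term $i=1$ can vanish only if $\mathsf n_3$ is real, and then its term $i=3$ is positive. All these quantities depend smoothly on $\sigma$.

Let $\mathcal H$ be a function of $(p,q)$. The system $\gamma_i\dot Z_i=\nabla^\perp_{Z_i}\mathcal H$ gives $m_1\dot p=\nabla_p^\perp\mathcal H$ and $m_2\dot q=\nabla_q^\perp\mathcal H$. Hence
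$$\frac d{dt}|p|^2=-\frac2{m_1}p^\perp\cdot\nabla_p\mathcal H,\qquad |p|^2\frac d{dt}\arg p=\frac1{m_1}p\cdot\nabla_p\mathcal H,\tag{2.1}$$
and likewise for $q$. Subtracting the two angular velocities,
$$|p|^2\dot\vartheta=-\frac1{m_1}(p\cdot\nabla_p+q\cdot\nabla_q)\mathcal H+\frac{|\mathsf z|^2-R^2}{m_1|\mathsf z|^2}\,q\cdot\nabla_q\mathcal H.\tag{2.2}$$
The point vortex Hamiltonian is
$$\mathcal H_0=\sum_{i<j}\frac{\gamma_i\gamma_j}{2\pi}\log|Z_i-Z_j|=\frac\sigma{2\pi}\log|p|+H(\mathsf z),$$
where $H(\mathsf z)=\frac{\gamma_3}{2\pi}(\gamma_1\log|\mathsf z-\gamma_2|+\gamma_2\log|\mathsf z+\gamma_1|)$. One has $\partial_\vartheta H(Re^{\mathrm i\vartheta})=m_1\alpha/2$. We denote by $\beta(\vartheta)$ the value of $m_1^{-1}p\cdot\nabla_p\mathcal H_0$ on $|\mathsf z|=R$.

## 3. The self-similar framework

### 3.1. The profiles

Set $\Omega_i(\xi,s)=\delta t\,\rho_i(Z_i+\sqrt{\delta t}\,\xi,t)$ and $w_i=\Omega_i-G$. Then $w_i$ has zero mass and zero first moments. With $X_{ij}=(Z_i-Z_j)/\sqrt{\delta t}$ and $u_i=K*\Omega_i$,
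$$\partial_s\Omega_i+\delta^{-1}(\gamma_iu_i+v_i)\cdot\nabla\Omega_i=\mathcal L\Omega_i,\qquad \mathcal L=\Delta+\tfrac12\xi\cdot\nabla+1.\tag{3.1}$$
Here $v_i$ is $\sum_{j\ne i}\gamma_ju_j(\cdot+X_{ij})$ minus its average with respect to $\Omega_i$. We use two known facts.

**(F1)** [5, Section 4] The $\Omega_i$ are positive Schwartz functions. For fixed $\delta$, as $t\to0$, $Z_i\to z_i^{\rm in}$ and $[w_i]_k\to0$ for every $k$.

**(F2)** [6, Section 4] A solution of an advection–diffusion equation with smooth, bounded, divergence-free drift is dominated, in the sense of rearrangements, by the heat flow of its symmetrized datum. Applying this from a time $t_0\to0$ gives $\int_D\Omega_i\le\int_{|\xi|<\lambda}G$ for every disc $D$ of radius $\lambda$.

In particular $\Omega_i\le\frac1{4\pi}$. We will often use that $|K*\varphi|\lesssim\|\varphi\|_{L^1}^{1/2}\|\varphi\|_{L^\infty}^{1/2}$. It shows that $u_i$ and $v_i$ are bounded.

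By (F1) we can fix $s_0=s_0(\delta)<0$ such that, for $s\le s_0$, the quantities $\epsilon$, $|Z_i-z_i^{\rm in}|$ and $[w]_k$ with $k\le2/\delta$ are at most $\delta^{200}$. All differential inequalities start at $s_0$. Since the drift in (3.1) is $O(1/\delta)$, testing against $r^{24}$ gives
$$\int r^{24}\Omega_i\lesssim\delta^{-24}.\tag{3.2}$$

### 3.2. The nonlinear Arnold functional

Let $\Psi_G=\Delta^{-1}G$ and $E(\varphi)=-\frac12\int\varphi\Delta^{-1}\varphi$. Recall that $E(\varphi)\ge0$ if $\varphi$ has zero mass. Define $F$ on $(0,\frac1{4\pi}]$ by $F(G)=-\Psi_G$. With $\ell(y)=\log\frac1{4\pi y}$,
$$F'(y)=\frac{e^\ell-1}{\ell}\simeq\frac1{y(1+\ell)},\qquad F'\ge1,\qquad F'(G)=A .$$
Let $\Phi$, $Y$ and $P$ be the primitives of $F$, $\sqrt{F'}$ and $yF'$ that vanish at $0$. For a probability density $\Omega=G+w\le\frac1{4\pi}$, put
$$B=\Phi(\Omega)-\Phi(G)-F(G)w,\qquad \mathcal B=\int B,$$
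$$\mathcal F=\int(\Phi(\Omega)-\Phi(G))+E(G)-E(\Omega)=\mathcal B-E(w),$$
$$\mathcal D=-\int(F(\Omega)+\Delta^{-1}\Omega)\mathcal L\Omega=\int\big(|\nabla Y(\Omega)|^2-P(\Omega)-\Omega^2\big)+\frac1{8\pi}.$$
We also set
$$\mathsf h=(\sqrt\Omega-\sqrt G)^2,\qquad g=Y(\Omega)-Y(G),\qquad \ell_*=\ell(\max(\Omega,G))\le r^2/4 .$$
Integrating $\sqrt{F'}$ and $(\Omega-y)F'$ between $G$ and $\Omega$ gives
$$g^2\simeq\frac{\mathsf h}{1+\ell_*}\lesssim B,\qquad w^2\le2B.\tag{3.3}$$
For these lower bounds it suffices to keep the middle third of the interval. In the other direction,
$$B\lesssim\mathsf h\ \text{ if }\Omega\le2G,\qquad B\le\Omega\,(F(\Omega)-F(G))\lesssim\mathsf h\log(2+r)\ \text{ if }\Omega\ge2G.\tag{3.4}$$

The linear input is the following.

**Proposition 3.1** ([9, Theorems 2.5, 2.8 and 4.2]). *Let $w\neq0$ have zero mass and zero first moments, with $\int Aw^2<\infty$. Then $J(w):=\frac12\int Aw^2-E(w)>0$. If moreover $\int A(|\nabla w|^2+r^2w^2)<\infty$, then the quadratic form $D(w):=-\langle Aw+\Delta^{-1}w,\mathcal Lw\rangle$ is positive at $w$.*

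In [9] the translations are removed by the conditions $\int w\,\xi_j/r=0$. The two versions are equivalent, because $\partial_1G$ and $\partial_2G$ lie in the kernel of both forms.

**Lemma 3.2.** *Let $\Omega\le\frac1{4\pi}$ be a positive Schwartz probability density with zero first moments and $\int r^6\Omega\le3\int r^6G$. If $\|w\|_{L^1}$ is small enough, then*
$$[w]_2^2\lesssim\mathcal B\lesssim\mathcal F\le\mathcal B,\qquad [w]_2^2+\|g\|_{H^1}^2+\int\mathsf h\lesssim\mathcal D .$$

*Proof.* By Cauchy–Schwarz and the moment bound, $[w]_2^2\lesssim\int\mathsf h/(1+r^2)$. By (3.3) this is at most $C\min(\mathcal B,\int\mathsf h)$. We prove the two coercivity bounds by contradiction, along sequences with $\|w_k\|_{L^1}\to0$ and $\Omega_k\to G$ almost everywhere.

◆ *The functional.* Suppose that $\mathcal F_k\le\mathcal B_k/k$. The functions $\hat w_k=w_k/\sqrt{\mathcal B_k}$ are bounded in $L^2$ and for $[\cdot]_2$. So a subsequence converges weakly to some $\hat w$ with zero mass and zero first moments. The logarithmic kernel is Hilbert–Schmidt on bounded sets, and the tails are uniformly small. Hence $E(\hat w)=\lim E(\hat w_k)\ge1$.

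On a compact set where $\Omega_k\to G$ uniformly, $B_k\ge\frac12(A-o(1))w_k^2$. Egorov's theorem and weak lower semicontinuity give $\frac12\int A\hat w^2\le1$. Thus $\hat w\ne0$ and $J(\hat w)\le0$, which is impossible.

◆ *The dissipation.* Define $U$ by $U(Y(y))=\frac y{4\pi}-P(y)-y^2$. Then
$$U'(Y(y))=\frac1{4\pi}\Big(1-\frac{1-e^{-\ell}}\ell-2e^{-\ell}\Big)\Big(\frac{\ell}{e^\ell-1}\Big)^{1/2},\qquad U''(Y(y))=\frac\ell2+O(1).$$
From $F'(G)\nabla G=-\nabla\Psi_G$ and $\Delta G=(\ell(G)-1)G$ we get
$$2\sqrt A\,\Delta Y(G)=A\Delta G-G=\tfrac1{4\pi}-AG-2G,$$
that is, $2\Delta Y(G)=U'(Y(G))$. Since $\mathcal D$ vanishes at $G$, Taylor's formula gives
$$\mathcal D=\int|\nabla g|^2+\int Wg^2,\qquad W=\int_0^1(1-\theta)\,U''(Y(G)+\theta g)\,d\theta\ge\frac{\ell_*}4-C .$$
Comparing the second-order expansions of the two formulas for $\mathcal D$ shows that, for $g/\sqrt A$ of zero mass,
$$D(g/\sqrt A)=\int|\nabla g|^2+\tfrac12U''(Y(G))g^2 .$$

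Let $\lambda^2=\int(|\nabla g|^2+\mathsf h)$. By (3.3), $\mathcal D\ge c\lambda^2-C\|g\|_{L^2}^2$. Suppose that $\mathcal D_k\le\lambda_k^2/k$. The functions $\hat g_k=g_k/\lambda_k$ are bounded in $H^1$, and we claim that they are tight in $L^2$.

Fix a large $N$ and consider the region $r^2/4\ge N+1$. Where $\ell(\Omega_k)\ge N$, we have $g_k^2\lesssim\mathsf h_k/N$. The rest of the region has measure $O(e^N\|w_k\|_{L^1})\to0$, so it is negligible by the embedding $H^1\subset L^4$. This proves the claim.

Hence a subsequence of $\hat g_k$ converges in $L^2$ and almost everywhere to some $\hat g\ne0$. The functions $w_k/\lambda_k$ are bounded in $L^2$ and for $[\cdot]_2$, and they converge almost everywhere to $\hat w=\hat g/\sqrt A$. So $\hat w$ has zero mass and zero first moments. Fatou's lemma gives $r\hat g\in L^2$ and $D(\hat w)\le0$, which is impossible. ∎

### 3.3. A test function for the quadrupole moment

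Let $\Pi=\mathsf f(r)\,\xi^2/r^2$ and $\chi=r\Pi/\Psi_G'(r)$, where $\xi^2$ is the complex square.

**Lemma 3.3.** *The function $\mathsf f$ exists and is positive. The function $\chi$ is smooth, with $|\nabla^j\chi|\lesssim(1+r)^{4-j}$ for $j\le2$. For $S\in\mathbb C$ and any Schwartz probability density $\Omega=G+w$,*
$$\int\Omega\,(K*\Omega)\cdot\nabla\chi=2\mathrm i\int\xi^2w+O([w]_2^2),\qquad \int G\,\nabla^\perp\mathrm{Re}(S\xi^2)\cdot\nabla\chi=\mathrm ic_*\bar S .$$

*Proof.* The positive function $\mathsf g=\Psi_G'$ solves (1.1) with $4$ replaced by $1$. So the solution that behaves like $r^2$ at $0$ satisfies $(r(\mathsf f'\mathsf g-\mathsf f\mathsf g'))'=3\mathsf f\mathsf g/r$. It follows that $\mathsf f/\mathsf g$ is positive and increasing. As $1/A$ has Gaussian decay, $\mathsf f=b_1r^2+O(r^{-2})$ at infinity, and necessarily $b_1>0$. We normalize $b_1=1$. This gives the bounds on $\chi$, and $\Delta^{-1}(\Pi/A)=\xi^2-\Pi$.

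We have $(K*G)\cdot\nabla\chi=2\mathrm i\Pi$. Since $\Psi_G'=-AG'$, integration by parts gives, for any stream function $\varphi$,
$$\int G\,\nabla^\perp\varphi\cdot\nabla\chi=2\mathrm i\int\varphi\,\Pi/A .$$
The choice $\varphi=\mathrm{Re}(S\xi^2)$ yields the second identity. The choice $\varphi=\Delta^{-1}w$ shows that the terms of the first identity that are linear in $w$ add up to $2\mathrm i\int w\Pi+2\mathrm i\int w(\xi^2-\Pi)$. The quadratic term is
$$\tfrac12\iint K(\xi-y)\cdot(\nabla\chi(\xi)-\nabla\chi(y))\,w(\xi)w(y)=O([w]_2^2).\qquad∎$$

## 4. Positions, energy and tails

The angular impulse satisfies $\int|x|^2\omega=4\delta t\sum_i\gamma_i$. Since $\sum_i\gamma_i|Z_i|^2=m_1|p|^2+m_2|q|^2$, this reads
$$m_2(|\mathsf z|^2-R^2)=-\epsilon^2\sum_i\gamma_i\mathsf j_i,\qquad \mathsf j_i:=\int r^2w_i.\tag{4.1}$$
So there is $c_1>0$ such that $8c_1\le\epsilon|X_{ij}|\le C$ whenever $\epsilon^2[w]_2$ is small.

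In this section we assume that, at the time considered, there is a small number $\eta\ge\max(\epsilon,\sqrt\delta)$ such that for all $i$
$$[w_i]_2\le\eta^{15/8},\qquad \int r^6\Omega_i\le3\int r^6G,\qquad \int_{r>c_1/\epsilon}\Omega_i\le\epsilon^{11}.\tag{S}$$
We put $\mathsf r=|\sigma|+\epsilon^2([w]_2+\eta^2)$.

### 4.1. The positions

Define
$$Q_i=\int\xi^2w_i,\qquad S_i=-\sum_{j\ne i}\frac{\gamma_j}{4\pi X_{ij}^2},\qquad \mathcal P=\sum_i\gamma_i\,\mathrm{Re}(S_iQ_i),$$
$$\phi_i(\xi)=\sum_{j\ne i}\frac{\gamma_j}{2\pi}\Big(\log\Big|1+\frac\xi{X_{ij}}\Big|-\mathrm{Re}\frac\xi{X_{ij}}\Big).$$

**Lemma 4.1.** *Under (S), $v_i=\nabla^\perp\phi_i+O(\epsilon^3\eta)$ for $r\le c_1/\epsilon$. Moreover,*
$$\big||\mathsf z|-R\big|+\Big|\frac d{dt}|p|^2-\alpha(\vartheta)\Big|+\Big|\frac d{dt}|q|^2-R^2\alpha(\vartheta)\Big|+|a(\arg p)'-\beta(\vartheta)|+a|\vartheta'|\lesssim\mathsf r,\tag{4.2}$$
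$$a\vartheta'=-\frac1{m_1}\Big(\frac\sigma{2\pi}-2\mathcal P\Big)+O\Big(\epsilon^2\max_i|\mathsf j_i|+\epsilon^2\eta^{12/5}\Big).\tag{4.3}$$

*Proof.* Let $\varphi$ be either $\Omega_j$ or the convolution of $\Omega_j$ with $\Omega_i(-\cdot)$. Then $Q=\int\xi^2\varphi$ equals $Q_j$ or $Q_i+Q_j$. We claim that, for $4c_1\le\epsilon|y|\le C$,
$$\Delta^{-1}\varphi(y)=\frac{\log|y|}{2\pi}-\frac1{4\pi}\mathrm{Re}\frac Q{y^2}+O(\epsilon^2\eta^{12/5}),\tag{4.4}$$
and that the gradients agree up to $O(\epsilon^3\eta^{12/5})$.

Indeed, $\varphi$ is a radial Gaussian plus a bounded function $\tilde w$ with zero mass and zero first moments. By interpolation,
$$[\tilde w]_3\lesssim[w]_2^{3/4}[w]_6^{1/4}\lesssim\eta^{7/5}.$$
The Gaussian gives the logarithm, up to $O(e^{-c/\epsilon^2})$. For $\tilde w$, expand $\log|1-\xi/y|$ to second order in $\xi$. Outside the disc $|\xi-y|<|y|/2$ the remainder is $O(\epsilon^3r^3)$, and its gradient in $y$ is $O(\epsilon^4r^3)$. Inside that disc $|\tilde w|$ has mass $O(\epsilon^{11})$, so the singular kernels contribute $O(\epsilon^{9/2})$ and $O(\epsilon^{11/2})$ respectively. This proves the claim.

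The formula for $v_i$ follows. Since $\dot Z_i=\sum_{j\ne i}\gamma_j\int(K*\rho_j)\rho_i$, we also get
$$\gamma_i\dot Z_i=\nabla_{Z_i}^\perp(\mathcal H_0+\mathcal P)+O(\epsilon^2\eta^{12/5}/|p|),$$
where $t$ and the $Q_j$ are frozen in the gradient. The function $\mathcal P$ is homogeneous of degree $-2$ in $Z$, and $|p|\,|\nabla_Z\mathcal P|\lesssim\epsilon^2[w]_2$. Now apply (2.1), (2.2) and (4.1). ∎

### 4.2. The energy identities

Write $\mathcal B_i,\mathcal F_i,\mathcal D_i$ for the functionals of Section 3.2 evaluated at $\Omega_i$. Set
$$\mathcal W=\sum_{i<j}\gamma_i\gamma_j\int\rho_i\Delta^{-1}\rho_j-\frac\sigma{2\pi}\log|p|-H(Re^{\mathrm i\vartheta}),$$
$$\mathbb E=\sum_i\gamma_i^2(E(G)-E(\Omega_i))+\mathcal W,\qquad \mathbb F=\sum_i\gamma_i^2\mathcal F_i+\mathcal W .$$

**Lemma 4.2.** *Under (S), $|\mathcal W|\lesssim\epsilon^2([w]_2+\eta^2)$ and*
$$c\sum_i\mathcal B_i-C\eta^4\le\mathbb F\le C\sum_i\mathcal B_i+C\eta^4.\tag{4.5}$$
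*Moreover,*
$$\mathbb E'=\sum_i\gamma_i^2\int(\Omega_i^2-G^2)+\mathcal N,\qquad \mathbb F'=-\sum_i\gamma_i^2\mathcal D_i+\mathcal N,\qquad |\mathcal N|\lesssim\epsilon^{11}+\frac{|\alpha(\vartheta)|+|\sigma|}a\,\mathsf r.\tag{4.6}$$

*Proof.* The bound on $\mathcal W$ follows from (4.4) and (4.1). Lemma 3.2 then gives (4.5).

We have $\frac d{dt}\frac12\int\omega\Delta^{-1}\omega=\delta\int\omega^2$. The self-interaction of $\rho_i$ is $\frac12\int\rho_i\Delta^{-1}\rho_i=-E(\Omega_i)+\frac1{8\pi}\log(\delta t)$, and $\int G^2=\frac1{8\pi}$. This gives the identity for $\mathbb E$, with
$$\mathcal N=2\delta t\sum_{i<j}\gamma_i\gamma_j\int\rho_i\rho_j-\frac\sigma{2\pi}(\log|p|)'-\frac{m_1}2\alpha(\vartheta)\vartheta'.$$
We bound $\mathcal N$ by (S) and (4.2). Finally, the drift in (3.1) is divergence-free, so $(\int\Phi(\Omega_i))'=\int(P(\Omega_i)-|\nabla Y(\Omega_i)|^2)$. This gives the identity for $\mathbb F$. ∎

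### 4.3. Moments adapted to the streamlines

Fix $i$ and drop this index. Let $r_0(s)$ be either $c_0/\epsilon$, with a small constant $c_0\le c_1/2$, or $\epsilon^{-1/2}$. Let $\chi_0$ be a smooth radial cutoff, equal to $1$ on the unit disc and to $0$ outside the disc of radius $2$. Define
$$\tilde\phi=\phi-\tfrac12\epsilon^2\beta(\vartheta)r^2,\qquad \zeta=r^2\exp\Big(\frac{4\pi}\gamma\chi_0(\xi/r_0)\,\tilde\phi\Big).$$
Then $\nabla^2\zeta=2\,\mathrm{Id}+O(\epsilon^2r_0^2)$. So $\zeta$ is convex, $r^2/2\le\zeta\le2r^2$, and $\xi\cdot\nabla\zeta\ge\frac32\zeta$.

Let $\mathsf V=\delta^{-3}(1-\chi_0(2\xi/r_0))$. Let $\Omega^c$ solve the linear equation (3.1), with the same drift and with $-\mathsf V\Omega^c$ added on the right, starting from $\Omega^c(s_0)=\Omega(s_0)$. Then $0\le\Omega^c\le\Omega$, and the lost mass is
$$\mathsf m(s)=\int(\Omega-\Omega^c)=\int_{s_0}^s\!\int\mathsf V\Omega^c .$$
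For an integer $2\le n\le1/\delta$, put
$$f=\zeta^n,\qquad I=\int f\Omega^c,\qquad \mathsf T=\int(u-K)\cdot\nabla f\;\Omega^c,\qquad \Xi=1+\frac{|\alpha(\vartheta)|+\epsilon^2\eta}a .$$

**Lemma 4.3.** *Under (S),*
$$I'+\frac12\int\mathsf Vf\Omega^c\le\int\Big(-\frac{3n}4\zeta^n+Cn^2\zeta^{n-1}+Cn\,\Xi\,\epsilon^2r_0^2\,\zeta^n+Cn\frac{\epsilon^3\eta}\delta\zeta^{n-\frac12}\Big)\Omega^c+\frac{|\mathsf T|}\delta.\tag{4.7}$$

*Proof.* Test the equation against $f$, and write the drift as $\delta^{-1}(\gamma K+v)+\delta^{-1}\gamma(u-K)$. The last part gives $\mathsf T$. The adjoint $\mathcal L^*=\Delta-\frac12\xi\cdot\nabla$ gives the first two terms.

For $r\le r_0$ we have the exact identity
$$\gamma K+\nabla^\perp\phi=\frac\gamma{4\pi}\nabla^\perp\log\zeta+\epsilon^2\beta\,\xi^\perp .$$
By (4.2), $X_{ij}'=(\mathrm i\beta/a+O(\Xi))X_{ij}$ and $(\epsilon^2\beta)'=O(\Xi\epsilon^2)$. Since $\phi$ is invariant under a common rotation of $\xi$ and the $X_{ij}$, it follows that
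$$\Big(\partial_s+\frac\beta a\,\xi^\perp\cdot\nabla\Big)\tilde\phi=O(\Xi\epsilon^2r^2).$$
As $\epsilon^2/\delta=1/a$, Lemma 4.1 gives
$$\big(\partial_s+\delta^{-1}(\gamma K+v)\cdot\nabla\big)\zeta=O(\Xi\epsilon^2r^2\zeta+\delta^{-1}\epsilon^3\eta\,r).$$
For $r\ge r_0$, the same operator applied to $f$ is $O(n\delta^{-1}f)$, which is at most $\frac12\mathsf Vf$. ∎

## 5. The nonlinear estimates

### 5.1. The expanding regime

Set $\mathcal X_i=\int\chi w_i$ and define the corrected angle
$$\tilde\vartheta=\vartheta-\frac{\epsilon^2}{m_1}\sum_i\mathrm{Im}(S_i\mathcal X_i).$$

**Proposition 5.1.** *For every $M\ge1$ there are $c,C,\delta_0>0$ with the following property. Let $\delta\le\delta_0$, and let $\eta$ be a constant with $\sqrt\delta\le\eta\le M\delta^{1/4}$. Suppose that on $[s_0,s_f]$*
$$\epsilon\le\eta,\qquad |\alpha(\vartheta)|\le Ma,\qquad |p|\ge\tfrac12\ \text{ when }s\le0 .$$
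*Suppose also that either $s_f\le\delta^{-3}$, or $\eta\le M\sqrt\delta$ and $s_f\le e^{c/\delta}$. Then on $[s_0,s_f]$ condition (S) holds, $|\tilde\vartheta-\vartheta|\le C\epsilon^4$, and*
$$[w]_2\le C\eta^2\sqrt\Lambda,\qquad \Lambda:=\log(e+\eta^2/\delta),\tag{5.1}$$
$$\Big|a\tilde\vartheta'+\frac1{m_1}\Big(\frac\sigma{2\pi}+c_*\epsilon^4\Sigma(\tilde\vartheta)\Big)\Big|\le C\delta^{1/10}\epsilon^2\eta^2.\tag{5.2}$$

*Proof.* Constants may depend on $M$. We have $\Xi\lesssim1$, and we take $r_0=c_0/\epsilon$ with $c_0$ so small that the third term in (4.7) is at most $n\zeta^n/8$. We work on a maximal interval on which
$$\text{(S) holds},\qquad [w]_2\le\kappa:=\eta^2L,\qquad \mathsf m\le\delta^{100}.$$
Steps 1 and 2 strictly improve these bounds, so this interval is $[s_0,s_f]$.

◆ *Step 1: the tails.* Since $\Omega$ has unit mass and zero first moments,
$$u(\xi)-K(\xi)=\int\big[K(\xi-y)-K(\xi)+(y\cdot\nabla)K(\xi)\big]\Omega(y)\,dy .$$
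On $|y|\le r/2$ the bracket is $O(|y|^2r^{-3})$. It is also harmonic in $y$ and vanishes at $y=0$, so its integral against $G$ on this disc is zero. This region therefore contributes $O(\kappa r^{-3})$.

On $|y|>r/2$ every term is $O(|y|^2r^{-3})$, except $K(\xi-y)$ on the annulus $r/2<|y|<2r$. Moreover,
$$\int_{|y|>r/2}|y|^2\Omega\lesssim\kappa(r):=\kappa+e^{-r^2/20}.$$

In the exceptional term we replace $\Omega$ by $\Omega^c$, at a cost $O(\sqrt{\mathsf m})$ in the velocity. Its contribution to $\mathsf T$ then becomes
$$\frac12\iint_{r/2<|y|<2r}K(\xi-y)\cdot(\nabla f(\xi)-\nabla f(y))\,\Omega^c(\xi)\Omega^c(y).$$
Since $\zeta$ is convex, this kernel is $O(n^2(\zeta(\xi)^{n-1}+\zeta(y)^{n-1}))$. By symmetry in $\xi$ and $y$, we conclude that
$$|\mathsf T|\lesssim\int\big(n^2\kappa(r)\zeta^{n-2}+n\sqrt{\mathsf m}\,\zeta^{n-1/2}\big)\Omega^c .$$

Note that $\delta^{-1}(\epsilon^3\eta+\sqrt{\mathsf m})\lesssim1$. So, by Young's inequality, the right side of (4.7) is at most
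$$\int\Big(-\frac n2\zeta^n+Cn^2\zeta^{n-1}+C\frac{n^2\kappa(r)}\delta\zeta^{n-2}\Big)\Omega^c .$$
Let $\varrho_n^2=C_1(L+n+\sqrt{n\kappa/\delta})$, with $C_1$ large. Where $\zeta\ge\varrho_n^2$, the integrand is at most $-\frac n4\zeta^n\Omega^c$. Therefore
$$I'+\frac n4I+\frac12\int\mathsf Vf\Omega^c\le\delta^{-4}\varrho_n^{2n}.$$
As $I(s_0)\le\varrho_n^{2n}$, we get $I\le2\delta^{-4}\varrho_n^{2n}$. The integral of $\int\mathsf Vf\Omega^c$ over any unit time interval obeys the same bound, up to a constant.

On the support of $\mathsf V$ we have $1\le(3\epsilon/c_0)^{2n}f$. Also $\epsilon^2\le\eta^2\min(1,4e^s)$. Summing over unit intervals,
$$\mathsf m\lesssim\delta^{-4}(3\varrho_n\eta/c_0)^{2n}(1+\max(s_f,0)).$$
If $s_f\le\delta^{-3}$, take $n=\lceil60L\rceil$. In the other case take $n=\lfloor c/\delta\rfloor$, with $c$ small; then $\varrho_n^2\le2C_1c/\delta$. Either way $3\varrho_n\eta/c_0\le1/e$, and so $\mathsf m\le\delta^{110}$.

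Now let $r_*=4\varrho_n$ with $n=\lceil60L\rceil$. Then
$$r_*^2\simeq L(1+\eta/\sqrt\delta)\lesssim L\delta^{-1/4}.$$
The bounds on $I$ and $\mathsf m$ give $\int_{r>r_*}\Omega\le2\delta^{110}$. By (3.2) and Cauchy–Schwarz,
$$\int_{r>r_*}r^{12}(\Omega+G)\le\delta^{40}.\tag{5.3}$$
Since $r_*\ll1/\epsilon$, this improves the last condition in (S).

◆ *Step 2: the energy.* We claim that $\mathcal B_i\lesssim\Lambda\mathcal D_i+\delta^{10}$. The region $r>r_*$ is negligible by (3.4) and (5.3). We split the disc $r\le r_*$ into three parts.

- Where $\Omega\le2G$, we have $B\lesssim\mathsf h$.
- Where $2G<\Omega\le\delta^{1/4}$, write $\Omega=G(\tilde r)$, so that $\tilde r^2\ge L/2$. Then $B\le\Omega\,(\Psi_G(r_*)-\Psi_G(\tilde r))\lesssim\Lambda\mathsf h$.
- The remaining set has measure $O(\delta^{-1/4}\kappa)=O(\delta^{1/4}L)$, and $B\lesssim L^2g^2$ on it. It contributes $O(L^{5/2}\delta^{1/8}\|g\|_{L^4}^2)$.

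Lemma 3.2 now proves the claim.

By (4.6), $|\mathcal N|\lesssim\eta^2[w]_2+\eta^4$. Using $[w]_2^2\lesssim\sum_i\mathcal D_i$, the claim and (4.5), we obtain
$$\mathbb F'\le-c\sum_i\mathcal D_i+C\eta^4\le-\frac c\Lambda\mathbb F+C\eta^4 .$$
Hence $\mathcal B_i\lesssim\Lambda\eta^4$. This gives (5.1) and improves the bounds on $[w]_2$.

Where $\ell_*\ge20L$ we have $\mathsf h\le\delta^{20}$. So (3.3) gives
$$\int_{r\le r_*}\mathsf h\lesssim L\mathcal B+\delta^{10}\lesssim L^2\eta^4.\tag{5.4}$$
Finally, $\Omega\le2G+2\mathsf h$ and $r_*^6L^2\eta^4\lesssim L^5\delta^{1/4}$. With (5.3), this improves the bound on the sixth moment in (S).

◆ *Step 3: the radial moments.* We show that $0\le\mathsf j_i\le\delta^{1/10}\eta^2$. By (F2), the function $\mathsf M(\lambda)=\int_{r>\lambda}w$ is nonnegative. We have
$$\mathsf j=\int_0^\infty2r\,\mathsf M\,dr,\qquad \mathcal R:=\int\Psi_Gw=\int_0^\infty\Psi_G'\mathsf M\,dr,\qquad \mathcal T:=-\int Gw=\int_0^\infty\frac r2G\,\mathsf M\,dr,$$
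and $\Psi_G'\simeq r/(1+r^2)$.

Define $r_1$ by $e^{-r_1^2/4}=\eta$, and let $\kappa_1=\delta^{1/8}L^2\eta^2$. From $|w|\le\mathsf h+2\sqrt{G\mathsf h}$, (5.3) and (5.4),
$$\int_{r_1}^\infty2r\,\mathsf M\,dr\le\int_{r>r_1}r^2|w|\lesssim r_*^2L^2\eta^4+L^2\eta^{5/2}\lesssim\kappa_1 .$$
Consequently
$$\mathcal R\lesssim\eta^{-1}\mathcal T+\kappa_1,\qquad \mathsf j\lesssim L\mathcal R+\kappa_1 .$$

Next, $E(G)-E(\Omega)=\mathcal R-E(w)$, with $0\le E(w)\le\mathcal B$. Also $\int(\Omega^2-G^2)\le-2\mathcal T+2\mathcal B$. So Lemma 4.2 gives
$$\mathbb E=\sum_i\gamma_i^2\mathcal R_i+O(L\eta^4),\qquad \mathbb E'\le-2\sum_i\gamma_i^2\mathcal T_i+CL\eta^4\le-c\eta\,\mathbb E+C\eta\kappa_1 .$$
Thus $\mathcal R_i\lesssim\kappa_1$, and $\mathsf j_i\lesssim L\kappa_1$, which is stronger than needed.

◆ *Step 4: the drift.* By interpolation, $|\mathcal X_i|\lesssim[w]_4\lesssim\eta L$. In particular $|\tilde\vartheta-\vartheta|\lesssim\epsilon^4$. By Lemma 4.1 and the boundedness of $v_i$, on the whole plane
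$$|v_i-\nabla^\perp\mathrm{Re}(S_i\xi^2)|\lesssim\epsilon^3(1+r)^3 .$$
We test (3.1) against $\chi$, and use Lemma 3.3 and the bound on the sixth moment. This gives
$$\delta\mathcal X_i'=2\mathrm i\gamma_iQ_i+\mathrm ic_*\bar S_i+O\big([w]_2^2+(\delta+\epsilon^2)[w]_4+\epsilon^3\big),$$
and the error is $O(\eta^3L)$. Multiply by $S_i$, take imaginary parts and sum:
$$2\mathcal P=-c_*\sum_i|S_i|^2+\delta\sum_i\mathrm{Im}(S_i\mathcal X_i')+O(\epsilon^2\eta^3L).$$
We insert this in (4.3) and use Step 3, together with $\eta^{2/5}\lesssim\delta^{1/10}$.

Since $\delta=a\epsilon^2$, the term with $\mathcal X_i'$ is absorbed in $a\tilde\vartheta'$. By (4.2), the error made in doing so is
$$a\,|(\epsilon^2S_i)'\mathcal X_i|\lesssim(a+1)\epsilon^4\eta L\lesssim\epsilon^2\eta^3L .$$
Finally, $\sum_i|S_i|^2=\epsilon^4\Sigma(\tilde\vartheta)+O(\epsilon^6)$. This proves (5.2). ∎

### 5.2. The collapsing case: proof of Theorem 1.2

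Here we take $\eta^2=\epsilon^2+\delta$, which depends on time, together with $r_0=\epsilon^{-1/2}$ and $n=40$. We assume as a bootstrap that
$$|\vartheta-\vartheta_0|\le\eta,\qquad \tfrac12\le\frac{|p|^2}{d^2}\le2,\qquad [w]_2\le\eta^{2-1/n},\qquad \int r^{12}\Omega_i\le C_1,\qquad \mathsf m\le\epsilon^{14}.$$
Then $\eta^2\simeq\delta/d^2$. So $\eta$ is as small as we wish for $t\le(1-C\delta)T_c$, once $C$ is large. Condition (S) follows from interpolation and Chebyshev's inequality. By (4.2), $\frac d{dt}|p|^2\simeq-1$, and hence
$$(\epsilon^2)'\simeq\epsilon^2(1+a^{-1}),\qquad (\eta^2)'\simeq\eta^2/a.\tag{5.5}$$

◆ *The moments.* Let $w^c=\Omega^c-G$, and insert $u=K*G+K*w^c+O(\sqrt{\mathsf m})$ in $\mathsf T$. There are three kinds of terms besides the $O(\sqrt{\mathsf m})$ error.

- The term without $w^c$ vanishes, by angular integration.
- The two terms linear in $w^c$ vanish if $f$ is replaced by $r^{2n}$. Since $|\nabla(f-r^{2n})|\lesssim\epsilon^2r^{2n+1}$, they are $O(\epsilon^2[w^c]_0)$.
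- After symmetrization, the quadratic term is $O([w^c]_0[w^c]_{2n-2})$. By Hölder's inequality this is $O([w^c]_0^{1+1/n}(1+I))$.

Therefore $|\mathsf T|\lesssim\eta^{2+\theta}(1+I)$, with $\theta=n^{-1}-n^{-2}>0$. Since $\eta^2/\delta=1+a^{-1}$, inequality (4.7) becomes
$$I'+\frac12\int\mathsf Vf\Omega^c\le-\frac n2I+C+C'(1+a^{-1})\eta^\theta(1+I),$$
where only $C'$ may depend on $C_1$. By (5.5), $\int a^{-1}\eta^\theta\,ds\lesssim\eta^\theta$. So Grönwall's lemma bounds $I$ independently of $C_1$. Multiplying by $\epsilon^{16}$, integrating by parts in time and using (5.5), we also get
$$\int_{s_0}^s\epsilon^{16}\int\mathsf Vf\Omega^c\lesssim\epsilon(s)^{16}.$$

Consider the weight $\Upsilon=(\sqrt{1+r^2}+C_2\epsilon^{-2})^{12}$. The drift in (3.1) is $O(1/\delta)$, and $(\epsilon^{-2})'\le-c/\delta$. So, for large $C_2$,
$$\big(\partial_s+\delta^{-1}(\gamma u+v)\cdot\nabla+\mathcal L^*\big)\Upsilon\le0 .$$
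On the support of $\mathsf V$ we have $\Upsilon\lesssim r^{48}\lesssim\epsilon^{16}f$. Since $\Omega-\Omega^c$ solves (3.1) with source $\mathsf V\Omega^c$, it follows that $\int\Upsilon(\Omega-\Omega^c)\lesssim\epsilon^{16}$. This improves the last two bootstrap bounds, if $C_1$ was chosen large.

◆ *The energy.* By (4.5), the quantity $\mathsf y=\mathbb F+C\eta^4$ satisfies $\mathsf y\gtrsim[w]_2^2+\eta^4$ for a suitable $C$. By (4.6), (5.5) and $\mathcal D_i\ge0$,
$$\mathsf y'\lesssim a^{-1}\eta^2\sqrt{\mathsf y}\simeq(\eta^2)'\sqrt{\mathsf y}.$$
Hence $[w]_2\lesssim\eta^2$. This improves the third bootstrap bound and gives the estimate on $\mathcal E$.

◆ *The positions.* Now $\mathsf r\lesssim\eta^4\simeq\delta^2/d^4$. We integrate (4.2) in $t$, using $\int_0^td^{-2k}\lesssim d(t)^{2-2k}$ for $k>1$. This gives, in turn,
$$|\vartheta-\vartheta_0|\lesssim\eta^4,\qquad \big||p|^2/d^2-1\big|\lesssim\eta^4,\qquad |\arg p-\arg(z_1-z_2)|\lesssim\eta^4 .$$
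The bootstrap is closed. Each $Z_i$ is a fixed linear combination of $p$ and $q$, so $|Z_i-z_i|\lesssim\eta^4d$. ∎

## 6. The slow dynamics

We apply Proposition 5.1 at each time $s$, with
$$\eta(s)=\max\Big(\sqrt\delta,\ \sup_{s'\le s}\epsilon(s')\Big).$$
For $t\le1$, as long as $|p|\ge\frac12$, it gives $\mathsf r\lesssim\delta^2$. Then (4.2) yields
$$\vartheta=\vartheta_0+O(\delta^2),\qquad |p|^2=1+\alpha_0t+O(\delta^2).$$
So the hypotheses of the proposition hold up to $s=0$. From now on $s\ge0$, and we write $\tilde\alpha=\alpha(\tilde\vartheta)$.

### 6.1. Proof of Theorem 1.1

Fix a small $\mu'>0$ and then a large $M$. We consider the maximal interval on which
$$a\ge\mu'\sqrt\delta,\qquad s\le\delta^{-3},\qquad |\alpha(\vartheta)|\le Ma,\qquad \eta\le M\epsilon .$$
We will show that it ends with $a=\mu'\sqrt\delta$. Below, $o(1)$ stands for $O(\delta^{1/10})$ with a constant depending on $M$. In the first two steps, all other constants are independent of $M$ and $\mu'$. By (4.2), (5.1) and (5.2),
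$$\tilde\vartheta'=-(1+o(1))\frac{c_*\delta^2\Sigma(\tilde\vartheta)}{m_1a^3},\qquad a'=\tilde\alpha-(1+o(1))a.\tag{6.1}$$
In particular, $\tilde\vartheta$ is decreasing.

◆ *The drift.* The ratio $\mathsf y=\tilde\alpha/a$ satisfies
$$\mathsf y'=\mathsf y\,(1-\mathsf y+o(1))+O(\delta^2a^{-4}),\qquad \mathsf y(0)=\frac{\alpha_0}{1+\alpha_0}+o(1).\tag{6.2}$$
Let $a_1$ be a large constant, and let $s_1$ be the first time at which $a=a_1\sqrt\delta$. Up to $s_1$, (6.2) keeps $\mathsf y$ in $[\mathsf y(0)/2,2]$. So
$$a\simeq\tilde\alpha\simeq\tilde\vartheta-\vartheta_e>0 .$$
Since $\tilde\vartheta$ decreases, $\eta\lesssim\epsilon$. Also $\frac d{dt}|p|^2=\tilde\alpha+o(1)a>0$.

By (6.1),
$$\int_0^s\delta^2a^{-4}\lesssim\int_0^s\frac{|\tilde\vartheta'|}{\tilde\vartheta-\vartheta_e}\lesssim L .$$
Hence (6.2) gives $\int_0^s|\mathsf y-1|\lesssim L+o(1)s$. Since $(\tau(\tilde\vartheta))'=(1+o(1))\delta^2\mathsf y^3$, we obtain
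$$\tau(\tilde\vartheta(s))=(1+o(1))\delta^2s+O(\delta^2L).\tag{6.3}$$
On the other hand, $\Theta-\tau(\tilde\vartheta)\simeq a^4$. Therefore $s_1$ is reached, and $\delta^2s_1=\Theta+o(1)$. The same two relations give $a\ge c_\theta$ for $s\le\theta\Theta\delta^{-2}$.

◆ *The turn.* After $s_1$, put $\hat a=a/\sqrt\delta$ and $\hat\alpha=\tilde\alpha/\sqrt\delta$. As long as $\tilde\vartheta$ is near $\vartheta_e$, (6.1) reads
$$\hat\alpha'\simeq-\hat a^{-3},\qquad \hat a'=\hat\alpha-(1+o(1))\hat a,\qquad \hat a(s_1)=a_1,\qquad 0<\hat\alpha(s_1)\le2a_1 .$$
Thus $\hat a\le3a_1$ and $\hat\alpha'\le-c$. The bound $|\alpha(\vartheta)|\le Ma$ then keeps $\tilde\vartheta$ near $\vartheta_e$.

While $\hat\alpha\ge0$ we have $\hat a'\ge-2\hat a$. So, if $\mu'$ is small, $\hat\alpha$ vanishes at a time $s_2\le s_1+C$, and $\hat a\simeq1$ on $[s_1,s_2]$. After $s_2$,
$$\hat a'\le-\tfrac12\hat a-c(s-s_2),\qquad |\hat\alpha(s)|\lesssim\int_{s_2}^s\hat a^{-3}\lesssim\hat a(s)^{-3}.$$
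Consequently $\eta\lesssim\epsilon$ and $|\alpha(\vartheta)|\lesssim\mu'^{-4}a$. Choosing $M$ to be a large multiple of $\mu'^{-4}$ closes the bootstrap. It follows that $\hat a$ reaches $\mu'$ at a time $s_3\le s_2+C$.

Let $T_\mu=e^{s_3}$. Since $|p|^2=e^sa$, we have $|p(T_\mu)|^2\le C\mu'|p(e^{s_1})|^2$. We take $\mu'$ so small that $C\mu'\le\mu^2$. Then $T_*\in(e^{s_1},T_\mu)$ and $|p(T_\mu)|\le\mu|p(T_*)|$.

At $T_*$ we have $\hat\alpha=o(1)$. So $\log T_*=s_2+o(1)$, and $\hat a\simeq1$ at that time. This proves (i). Part (ii) follows from (5.1), (4.2) and (6.3), since $\tau(\tilde\vartheta)=\Theta+o(1)$ on $[s_1,s_3]$.

◆ *Comparison with the inviscid motion.* For $\log(e+t)\le1/\delta$ we have $\mathsf r\lesssim\delta^2$ and $|p|^2\simeq d^2\simeq1+t$. Integrating (4.2) gives first
$$|\vartheta-\vartheta_0|+\big||p|^2/d^2-1\big|\lesssim\delta^2\log(e+t),$$
and then $|\arg p-\arg(z_1-z_2)|\lesssim\delta^2\log^2(e+t)$. This proves (iii). ∎

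### 6.2. Proof of Theorem 1.5

The functions $\alpha$ and $\Sigma$ differ by $O(\delta^2)$ from their values at $\sigma=0$. We fix $M$ large in terms of $\alpha_0$ and use the second alternative of Proposition 5.1. Assume as a bootstrap that $s\le e^{c/\delta}$ and
$$|\tilde\vartheta-\vartheta_0|\le\delta^{1/11},\qquad \alpha_0/2\le a\le2+\alpha_0 .$$
Then $\eta^2\simeq\delta$. By (5.2), (4.2) and the choice of $\sigma$,
$$\tilde\vartheta'=-\frac{c_*\delta^2}{m_1a}\Big(\frac{\Sigma(\tilde\vartheta)}{a^2}-\frac{\Sigma(\vartheta_0)}{\alpha(\vartheta_0)^2}+O(\delta^{1/10})\Big),\qquad a'=\tilde\alpha-a+O(\delta^2).$$
In particular $\tilde\vartheta'=O(\delta^2)$, and so $a-\tilde\alpha=e^{-s}+O(\delta^2)$. This improves the bounds on $a$.

For $s\le L$, the angle moves by $O(\delta^2L)$. For $s\ge L$, the parenthesis equals
$$\frac\Sigma{\alpha^2}(\tilde\vartheta)-\frac\Sigma{\alpha^2}(\vartheta_0)+O(\delta^{1/10}).$$
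When $|\tilde\vartheta-\vartheta_0|=\delta^{1/11}$, this has the sign of $\tilde\vartheta-\vartheta_0$, because $(\Sigma/\alpha^2)'(\vartheta_0)>0$. So $\tilde\vartheta$ cannot reach the boundary, and the bootstrap holds up to $s=e^{c/\delta}$.

The estimates of the theorem now follow from (5.1) and (4.2). They imply that the negative part of $\omega(t)$ has mass at least $|\gamma_3|/2$. The total circulation is positive, so the last assertion follows. ∎
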